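# Sharp Gevrey thresholds for sums of squares with the Oleĭnik–Radkevič stratification

Claude

*Autonomous unpublished manuscript*

## 1. Results

Fix integers $1\le p<q$ with $q\ge3$, and put $m=q-p$. Let $\mathcal C(p,q)$ be the class of operators $P=X_1^2+X_2^2+X_3^2$ near $0\in\mathbb R^3_{t,y,z}$, where

$$X_1=\partial_t,\qquad X_j=a_j\partial_t+t^{p-1}f_j\partial_y+t^{q-1}g_j\partial_z\quad(j=2,3),$$

the coefficients are real and analytic, and

$$(f_2,f_3)(0)\ne0,\qquad (g_2,g_3)(0)\neq0,\qquad h:=f_2g_3-f_3g_2\ne0\ \text{ for }t\ne0 .$$

For $p\ge2$ this is Case I in the classification of Bove and Tartakoff [BT]. These operators have the same Poisson–Treves stratification as the Oleĭnik–Radkevič operator $\partial_t^2+t^{2p-2}\partial_y^2+t^{2q-2}\partial_z^2$. The operator $P$ has *type $I_r$* if $h(t,0,0)$ vanishes to order $r$.

We call $P$ *$G^s$-hypoelliptic* if $Pu\in G^s$ implies $u\in G^s$ on every open subset of some neighbourhood of $0$.

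**Previous results.**

- The Oleĭnik–Radkevič operator is $G^s$-hypoelliptic exactly for $s\ge q/p$ (Christ [Ch97]; Bove–Tartakoff [BT97]).
- The main theorem of [BT] treats type $I_0$: if $Pu$ is analytic, then $u$ is microlocally $G^{q/p}$. Its sharpness is conjectured there, and the types $I_r$ with $r>0$ are deferred.
- For the whole class, the best bound I know is the general one, $s\ge q$ (Derridj–Zuily [DZ]; see also [ABC]).
- Later sharpness theorems, such as [ABM, BM24, Chi], concern explicit model operators.

We prove the sharpness conjecture and find the best exponent valid for all of Case I.

**Theorem 1.** *Let $P\in\mathcal C(p,q)$.*

**(a)** *$P$ is $G^s$-hypoelliptic for every $s\ge\max(q/p,\,4/3)$. If $h=t^re$ with $r\geq0$, $e$ analytic and $e(0)\neq0$, this holds for every $s\ge q/p$.*

**(b)** *$P$ is not $G^s$-hypoelliptic for any $1\le s<q/p$.*

**(c)** *For even $r\ge2$, the type $I_r$ operator*
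$$P_r=\partial_t^2+t^{2p-2}(\partial_y+t^m\partial_z)^2+\big(t^{q-1}(z^2+t^r)\partial_z\big)^2$$
*is $G^s$-hypoelliptic if and only if*
$$s\ge\max(q/p,\,s_r),\qquad s_r=\frac{4r+2q}{3r+2q}.$$

Thus every operator of type $I_0$ has threshold exactly $q/p$. If $q/p\ge4/3$, so does every operator in $\mathcal C(p,q)$.

Since $s_r\to4/3$, the exponent $\max(q/p,4/3)$ is optimal for the class, for every $(p,q)$. In particular, the stratification determines the threshold within Case I if and only if $q/p\ge4/3$.

Treves [Tr] conjectured that a sum of squares is analytic hypoelliptic exactly when all its Poisson strata are symplectic. Albano, Bove and Mughetti [ABM] disproved this in dimensions at least four. Bove and Mughetti proposed three-dimensional candidates of the following kind (see [BM20]). To my knowledge, none had been shown to be a counterexample.

**Theorem 2.** *The operator*
$$Q=\partial_x^2+\partial_y^2+(y\partial_z)^2+(x^3\partial_z)^2+(x^2z\partial_z)^2$$
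*has a single Poisson stratum, which is symplectic. It is not $G^s$-hypoelliptic for $1\le s<6/5$. Hence Treves' conjecture is false in dimension three.*

Cases IIa and IIb of [BT] are not treated here.

**Methods.** Section 3 combines Tartakoff's idea of correcting a localized derivative [Ta] with the parameter trick of Masuda and Angenent (see [An]). Section 4 uses entire Wronskians, following Christ [Ch91], and a Bernstein-type inequality that allows us to freeze coefficients. Section 5 is a compactness argument in the spirit of L. Simon's three-annulus lemma. Auxiliary notation is local to each section.

## 2. Preliminaries

**Normal form.** A constant rotation of $(X_2,X_3)$ changes neither $P$ nor $h$, so we may assume $f_2(0)g_2(0)\ne0$. Replacing $z$ by $-z$ if necessary, we have $g_2/f_2>0$.

Take $t(g_2/f_2)^{1/m}$ as the new variable $t$. This multiplies $t$ and $\partial_t$ by units, and changes $\partial_y,\partial_z$ by multiples of $t\partial_t$. By row reduction, $(X_j)$ is an invertible analytic matrix applied to

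$$Z_1=\partial_t,\qquad Z_2=t^{p-1}Y,\qquad Z_3=t^{q-1}h\,\partial_z,\qquad\text{where }Y=\partial_y+t^m\partial_z .$$

Therefore

$$P=\sum Z_ia_{ij}Z_j+\sum b_jZ_j, \tag{2.1}$$

with real analytic coefficients and $(a_{ij})$ symmetric and positive definite. The operator is elliptic for $t\ne0$, and is $C^\infty$-hypoelliptic by Hörmander's theorem [H67].

**Solvability.** Let $Q_\rho=(-\rho,\rho)^3$. Unlabelled norms are $L^2$ norms. Since $\|v\|\le C\rho\|\partial_tv\|$ on $C_c^\infty(Q_\rho)$, the form of $-P$ is coercive for small $\rho$. The Lax–Milgram lemma then solves $Pu=f$ in the completion of $C_c^\infty(Q_\rho)$ for the norm $\|Zu\|$, with

$$\|u\|^2+\|Zu\|^2\le C|\langle f,u\rangle|. \tag{2.2}$$

**Uniform Gevrey estimates.** Suppose $P$ is $G^s$-hypoelliptic in $\Omega$. For $K\Subset\Omega$ and $B>0$ there is $C$ such that

$$\sup_K|\partial^\alpha u|\le C^{|\alpha|+1}\alpha!^s\Big(\|u\|_{L^2(\Omega)}+\sup_\beta\sup_\Omega\frac{|\partial^\beta Pu|}{B^{|\beta|}\beta!^s}\Big). \tag{2.3}$$

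This standard fact follows from Baire's theorem in the Banach space normed by the expression in parentheses. To obtain (2.3) for null solutions, it suffices that all null solutions in $\Omega$ be $G^s$.

**Lemma 3.** *Put $\nu_\ell(t)=\ell^{1/q}+\ell^{1/2}|t|^{q/2-1}$ and $W=\eta t^{p-1}+\zeta t^{q-1}$. Uniformly in real $\eta,\zeta$,*

$$\|\nu_{|\zeta|}v\|\le C(\|v'\|+\|Wv\|),\qquad v\in C_c^\infty(\mathbb R).$$

*Proof.* By scaling and a change of sign, assume $\zeta=1$. Partition $\mathbb R$ into intervals $I$ on which $\nu_1\asymp|I|^{-1}$. The identity $tW'-(p-1)W=mt^{q-1}$ and Markov's inequality give

$$\sup_I|W|\ge c|I|\sup_I|t|^{q-2}\ge c'|I|^{-1}.$$

Since $W$ has bounded degree, $|W|\ge c''|I|^{-1}$ on a fixed fraction of $I$. Poincaré's inequality gives $|I|^{-1}\|v\|_I\le C(\|v'\|_I+\|Wv\|_I)$. Square and sum. ∎

## 3. Regularity

Let $s\ge q/p$ and $\gamma=1-1/s$, so that $\gamma\ge m/q$. For large $\lambda$ put $\delta=\lambda^{-1/q}$ and $\langle t\rangle=|t|+\delta$. Then $\lambda^{-\gamma}\langle t\rangle^{-m}\le1$. Consider the following condition.

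**(H)** There are $c,C>0$ such that, for real $(t,y,z)$ near $0$ and all large $\lambda$,
$$|h(t+at,y,z+a')|\le C\big(|h(t,y,z)|+\lambda^{-1/2}\langle t\rangle^{-q/2}\big)$$
whenever $a,a'\in\mathbb C$ satisfy $|a|\le c\lambda^{-\gamma}\langle t\rangle^{-m}$ and $|a'|\le c\lambda^{-\gamma}$.

**Proposition 4.** *Assume (H). If $Pu\in G^s$ near a point $(0,y_0,z_0)$ close to $0$, then $\|\partial_z^Nu\|\le C^{N+1}N^{sN}$ for all $N$, on a neighbourhood of that point.*

### 3.1. The positive assertions of Theorem 1

Condition (H) holds in three cases.

*Case 1: $h=t^re$, with $e$ a unit.* This is immediate, because $|a|\le c$.

*Case 2: $s\ge4/3$.* Put $l=\lambda^{-\gamma}\langle t\rangle^{1-m}$. Taylor's formula gives
$$h(t+at,y,z+a')=h+L(a,a')+O(l^2),$$
with $L$ linear. For real admissible $(a,a')$ and $t\ne0$, the left side has the sign of $h$. Using both $\pm(a,a')$, we obtain Glaeser's bound $|L|\le|h|+Cl^2$. By linearity, twice this bound holds for complex arguments. It extends to $t=0$ by continuity.

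Finally, $l^2\le\lambda^{-1/2}\langle t\rangle^{-q/2}$. Indeed, both sides are constant multiples of powers of $\langle t\rangle$. The inequality holds at $\langle t\rangle=1$ because $\gamma\ge1/4$, and at $\langle t\rangle=\delta$ because $\gamma\ge m/q$.

*Case 3: $h=z^2+et^r$, with $e>0$, $r$ even and $s\ge s_r$.* The left side of (H) is at most $C(h+\lambda^{-2\gamma})$, and $2\gamma\ge r/(2r+q)$. Comparing $|t|$ with $\lambda^{-1/(2r+q)}$ gives
$$t^r+\lambda^{-1/2}\langle t\rangle^{-q/2}\ge c\lambda^{-r/(2r+q)},$$
which proves (H).

Now let $Pu\in G^s$, and let $\eta,\zeta$ be dual to $y,z$. Proposition 4 shows that, over $t=0$, the Gevrey wave front set $WF_s(u)$ lies in $\{\zeta=0\}$.

The coordinates $(t,y+z,z)$ preserve the class $\mathcal C(p,q)$ and the function $h$. Each of the three cases persists after returning to normal form. Hence $WF_s(u)$ also lies in $\{\zeta=\eta\}$.

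Since $WF_s(u)\subset\operatorname{Char}P$ [H, Theorem 8.6.1], it is empty. This proves (a) and the sufficiency in (c).

### 3.2. Proof of Proposition 4

Translate the point to $0$.

**Step 1: reduction.** We consider two settings.

**(L)** Here $d=1-(y^2+z^2)/\rho^2$ and $\Omega=\{|t|<\rho,\ d>0\}$. The function $u$ is smooth near $\overline\Omega$ and vanishes near $t=\pm\rho$. The function $f=Pu$ is $G^s$ near $\overline\Omega$ and vanishes near $t=0$.

**(T)** Here $d=1$ and $\Omega=(-\rho,\rho)\times\mathbb T^2$. The coefficients $a_{ij},b_j,h$ are evaluated at $(t,\pi(y),\pi(z))$, where $\pi$ is a periodic $G^s$ function with small range that equals the identity near $0$. The function $u\in C^\infty(\overline\Omega)$ vanishes at $t=\pm\rho$, and $f=Pu\in G_c^s(\Omega)$.

Put $\varphi=d^q$. In both settings we shall prove

$$\|\varphi^N\partial_z^Nu\|\le C^{N+1}N^{sN}. \tag{3.1}$$

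This suffices, for the following reason. Given $Pu=f\in G^s$ near $0$, cut off $f$ and solve the Dirichlet problem in (T) by Lax–Milgram. The solution $v$ is smooth on $\overline\Omega$, by Hörmander's theorem and ellipticity at the boundary. Near $0$, the difference $u-v$ is a null solution, and it is analytic for $t\ne0$. Its product with a $G^s$ cutoff in $t$ falls under (L), with a smaller $\rho$.

**Step 2: jets.** Let $\kappa>0$ be a small constant, to be chosen later. Put
$$\lambda=(N/\kappa)^s,\qquad\varepsilon=N/\lambda=\kappa\lambda^{-\gamma}.$$
Take $N$ so large that $\delta\le\kappa$. Until $\kappa$ is fixed, constants are independent of $\kappa$ and $N$.

For functions depending also on $\sigma=(\sigma_1,\sigma_2)$, define

$$Jg=\big(\lambda^{-|k|}\partial_\sigma^kg|_{\sigma=0}\big)_{|k|\le N},\qquad [a]=\sum_{|k|\le N}\frac{\varepsilon^{|k|}}{k!}\big|\partial^k_\sigma a|_{\sigma=0}\big| .$$

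We use the Euclidean norm on jets. The seminorm $[\,\cdot\,]$ is submultiplicative. If $a$ is holomorphic in the bidisc of radius $2\varepsilon$, then $[a]\le4\sup|a|$. Leibniz's formula and $\binom kl\le N^{|l|}/l!$ give

$$|J(ag)|\le[a]\,|Jg|. \tag{3.2}$$

Put $D=\partial_{\sigma_1}-\partial_{\sigma_2}$. If $e|_{\sigma=0}=0$, the same argument gives

$$|J(eDg)|\le2\lambda[e]\,\big|J(g-g|_{\sigma=0})\big|. \tag{3.3}$$

**Step 3: an almost contact deformation.** Let $\chi=\chi_0(t/\delta)$, where $\chi_0$ is smooth, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. Define

$$\Phi=(T,\,y,\,z+\sigma_1\varphi),\qquad T=t\big(1+(\sigma_1+\sigma_2)\chi t^{-m}Y\varphi\big)^{1/m}.$$

Where $\chi=1$ and $\sigma_2=0$, this map preserves the plane field spanned by $\partial_t$ and $Y$. The second parameter lets us recover $\partial_z$. Indeed $DT=0$, so $G=g\circ\Phi$ satisfies $DG=\varphi\,(\partial_zg)\circ\Phi$.

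The chain rule gives

$$\begin{aligned}
(Z_1g)\circ\Phi&=T_t^{-1}Z_1G,\\
(Z_2g)\circ\Phi&=(T/t)^{p-1}\Big(Z_2G-\frac{Z_2T}{T_t}Z_1G\Big)+T^{p-1}\frac{Y\varphi}{\varphi}\big(\sigma_2\chi-\sigma_1(1-\chi)\big)DG,\\
(Z_3g)\circ\Phi&=\frac{(T/t)^{q-1}}{1+\sigma_1\varphi_z}\Big(Z_3G-\frac{Z_3T}{T_t}Z_1G\Big)+T^{q-1}\frac{h\circ\Phi-h}{\varphi}DG .
\end{aligned}$$

Write these identities as

$$(Z_jg)\circ\Phi=Z_jG+\sum_lm_{jl}Z_lG+(e_j+\sigma_2e_j')DG, \tag{3.4}$$

where $e_2'=T^{p-1}\chi Y\varphi/\varphi$ and $e_1'=e_3'=0$. Each $e_j$ vanishes at $\sigma=0$. Introduce the weight

$$\mu=d^{-1}\big(\nu_\lambda+\lambda|t^{q-1}h|\big).$$

It satisfies $(d\delta)^{-1}\le\mu\le C\lambda\langle t\rangle^{q-1}/d$. We claim that

$$[m_{jl}]+\delta[\nabla m_{jl}]+[a_{ij}\circ\Phi-a_{ij}]\le C\kappa,\qquad\lambda[e_j]\le C\kappa\mu,\qquad[e'_j]\le C/d. \tag{3.5}$$

In (L), these coefficients are holomorphic in the bidisc of radius $2\varepsilon$. The first and last bounds follow from
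$$|\partial_t^n(\chi t^{-m})|\le C_n\langle t\rangle^{-m-n},\qquad\varepsilon\langle t\rangle^{-m}\le\kappa,\qquad|Y\varphi|\le C\varphi/d.$$
Since $e_2$ is supported in $|t|\le2\delta$ and $N\le\kappa\lambda^{p/q}$, we have
$$\lambda[e_2]\le CN\delta^{p-1}/d\le C\kappa/(d\delta).$$
For $e_3$, the displacements in $\Phi$ are at most $C\kappa\varphi/d$ times those allowed in (H). The Schwarz lemma therefore gives

$$[h\circ\Phi-h]\le C\kappa\,\frac\varphi d\big(|h|+\lambda^{-1/2}\langle t\rangle^{-q/2}\big), \tag{3.6}$$

which is the required bound.

In (T) we have $T=t$, and $e_3$ is the only nonzero error coefficient in (3.4). Since $\varepsilon N^{s-1}=\kappa^s$,
$$[\pi(z+\sigma_1)-\pi(z)]\le\sum_{k=1}^N(C\varepsilon)^kk!^{s-1}\le C'\varepsilon .$$
Substitute this in the power series of $a_{ij}$ and $h$, using (H) and Cauchy's estimates for $h$. This gives (3.6) and (3.5) again.

In both settings $[b_j\circ\Phi]\le C$ for the same reasons. Also $|J(f\circ\Phi)|\le C$. Indeed, near $\operatorname{supp}f$ the map $\Phi$ is analytic and independent of $N$, so the $k$-th component of the jet is at most $C(C\kappa^s)^{|k|}$.

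**Step 4: a weighted estimate.** Put
$$U=u\circ\Phi,\qquad\mathbf u=J(U-u),\qquad E=\|Z\mathbf u\|+\lambda\|u\|_{C^1}.$$
The vector $\mathbf u$ is smooth, vanishes on $\partial\Omega$, and is $O(d^{q-1})$ for each fixed $N$. Let $\Pi$ be the projection onto the components with $k_2\ge1$. We claim that

$$\|Nd^{-1}\Pi\mathbf u\|\le C\kappa E,\qquad\|\mu\mathbf u\|\le CE. \tag{3.7}$$

By the chain rule,
$$\partial_{\sigma_1}U=\frac{\varphi}{1+\sigma_1\varphi_z}\partial_zU+\beta_1Z_1U,\qquad\partial_{\sigma_2}U=\beta_2Z_1U,$$
where $[\beta_i]\le C\langle t\rangle^{1-m}\varphi/d$. Hence $N[\beta_i]/d\le C\kappa\lambda$ and $\mu[\beta_i]\le C\lambda$.

The second identity gives $|\Pi\mathbf u|\le\lambda^{-1}[\beta_2]\,|JZ_1U|$, which proves the first claim. Applying the first identity to the components with $k_2=0$, we obtain

$$\mathbf u=\lambda^{-1}\varphi A\,\partial_z\mathbf u+\mathbf r,\qquad\|\mu\mathbf r\|\le CE. \tag{3.8}$$

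Here $A(y,z)$ is multiplication of jets by $(1+\sigma_1\varphi_z)^{-1}$, followed by a projection and a shift of indices. Thus $A$ and $\nabla A$ are uniformly bounded. From (3.8),
$$d^{-1}\lambda|t^{q-1}h|\,|\mathbf u|\le C|Z_3\mathbf u|+\mu|\mathbf r|.$$

It remains to bound $d^{-1}\nu_\lambda\mathbf u$. Suppose that $g,v$ are compactly supported $H^1$ functions, that $g=\ell^{-1}\partial_zv+g_1$, and that $0\le w(t)\le\nu_\ell(t)$. Then

$$\|wg\|\le C(\|Zg\|+\|Zv\|)+\|wg_1\|. \tag{3.9}$$

To see this, take the Fourier transform (or series) in $(y,z)$ and apply Lemma 3. For $|\zeta|\ge\ell$ use $w\le\nu_{|\zeta|}$. For $|\zeta|\le\ell$ use $w|\zeta|/\ell\le\nu_{|\zeta|}$.

Take a partition of unity $\theta_i(y,z)$, $i\ge0$, with $d\asymp2^{-i}$ on $\operatorname{supp}\theta_i$ and $|\nabla\theta_i|\le C2^i$. In (T), take only $\theta_0=1$. By (3.8), we may apply (3.9) with

$$\ell=2^{qi}\lambda,\qquad w=2^i\nu_\lambda,\qquad g=\theta_i\mathbf u,\qquad v=2^{qi}\theta_i\varphi A\mathbf u,$$

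and $g_1=\theta_i\mathbf r-\lambda^{-1}\partial_z(\theta_i\varphi A)\,\mathbf u$. Squaring and summing gives
$$\|d^{-1}\nu_\lambda\mathbf u\|\le C(E+\|d^{-1}\mathbf u\|).$$
The last term is finite, and it is absorbed because $\nu_\lambda\ge\delta^{-1}$. This proves (3.7). In particular, $\|d^{-1}\mathbf u\|\le C\delta E$.

**Step 5: the energy estimate.** The $k$-th component of $J(\sigma_2DU)$ is $k_2(\mathbf u_{k+(1,-1)}-\mathbf u_k)$. Hence
$$|J(\sigma_2DU)|\le|\mathbf u|+2N|\Pi\mathbf u|.$$
Put $G_j=(Z_ju)\circ\Phi$ and $F_i=\sum_j(a_{ij}\circ\Phi)G_j$. By (3.2)–(3.5) and (3.7), we have in $L^2$

$$JG_j=Z_j\mathbf u+O(\kappa E),\qquad JF_i=\sum_ja_{ij}Z_j\mathbf u+O(\kappa E).$$

Composing $Pu=f$ with $\Phi$ gives

$$\sum_i\Big(Z_iF_i+\sum_lm_{il}Z_lF_i+e_iDF_i+\sigma_2e_i'DF_i\Big)+\sum_j(b_j\circ\Phi)G_j=f\circ\Phi .$$

Apply $J$ and pair with $\mathbf u$. After integration by parts, the terms $Z_iF_i$ contribute
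$$-\sum\langle a_{ij}Z_j\mathbf u,Z_i\mathbf u\rangle+O(\kappa E^2).$$
The other terms on the left are bounded as follows.

- The $m_{il}$ terms are at most $C\kappa E(E+\delta^{-1}\|\mathbf u\|)$, after integration by parts.
- The $e_i$ terms are at most $C\kappa E\|\mu\mathbf u\|$, by (3.3).
- The jet of $\sigma_2e_i'DF_i$ lies in the range of $\Pi$. By (3.3), it contributes at most $CE\|Nd^{-1}\Pi\mathbf u\|$.
- The $b_j$ terms are at most $CE\|\mathbf u\|$.

Each of these is $O(\kappa E^2)$ by (3.7). Hence $\|Z\mathbf u\|^2\le C\kappa E^2+CE$. Fixing $\kappa$ small gives $E\le C\lambda$.

Finally, $\varphi^N\partial_z^Nu=D^NU|_{\sigma=0}$ has norm at most $(2\lambda)^N\|\mathbf u\|$. This proves (3.1). ∎

## 4. The lower bound $q/p$

### 4.1. A nonlinear eigenvalue problem

**Lemma 5.** *Let $-1\le\beta\le1$ and*
$$V=t^{2q-2}+2\beta\omega t^{p+q-2}+\omega^2t^{2p-2}.$$
*The set of $\omega\in\mathbb C$ for which $u''=Vu$ has a nonzero bounded solution on $\mathbb R$ is nonempty, closed and discrete. At each end of $\mathbb R$, every nonzero solution has size $\exp(\pm(1+o(1))|t|^q/q)$.*

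*Proof.* We use the Liouville–Green theorem [O, Chapter 6]. If $\operatorname{Re}\sqrt V>0$ on $[t,\infty)$ and $S'=\sqrt V$, there is a recessive solution $V^{-1/4}e^{-S}(1+\epsilon)$ with

$$|\epsilon|+|V^{-1/2}\epsilon'|\le C(e^{I(t)}-1),\qquad I(t)=\int_t^\infty\big|V^{-1/4}(V^{-1/4})''\big| .$$

Every independent solution is asymptotic to a nonzero multiple of $V^{-1/4}e^S$.

For $t\ge T=C(1+|\omega|)^{1/m}$, expand $\sqrt V=\sum_j c_j\omega^jt^{q-1-jm}$. Let $S_+$ be its termwise primitive, with a term $\log t$ if $jm=q$. The corresponding recessive solution $u_+$ is given by a Volterra series and is entire in $\omega$. Its Cauchy data are $O(e^{CT^{q+1}})$ at $T$, and also at $0$ by Gronwall's inequality.

Define $S_-$ and $u_-$ in the same way for the potential $V(-t)$. Then
$$\mathcal W(\omega)=-(u_+u_-)'(0)$$
is entire of finite order. Its zeros are exactly the values of $\omega$ in question.

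Let $U_k(x)=\sqrt{2x/(\pi k)}\,K_{1/(2k)}(x^k/k)$. This is the solution of $U''=x^{2k-2}U$ asymptotic to $x^{(1-k)/2}e^{-x^k/k}$. The Bessel series gives $-U_k(0)U_k'(0)=1/\sin\frac\pi{2k}$. Thus
$$\mathcal W(0)=2/\sin\tfrac\pi{2q}\ne0,$$
so the zeros are discrete.

For $\beta=\pm1$ we use the theorem of Hoshiro [Ho] and Costin–Costin [CC]. It states that $u''=(t^l-\omega t^k)^2u$ has a nonzero bounded solution for some complex $\omega$, whenever $0\le k<l$ and $(k,l)\ne(0,1)$. It applies because $q\ge3$.

Now let $|\beta|<1$ and $\omega\to+\infty$. For $t>0$ we have $V\asymp t^{2p-2}(t^m+\omega)^2$, so $I(t)\le C/(\omega t^p)$. The primitives $S_\pm$ extend to $t=0$, and homogeneity gives
$$S_\pm(0)=\omega^{q/m}(c_\pm+c'_\pm\log\omega).$$

The functions $\omega^{1/(2p)}e^{S_\pm(0)}u_\pm(\omega^{-1/p}x)$ solve equations that converge to $U''=x^{2p-2}U$. Locally uniformly in $x\ge1$, they equal
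$$x^{(1-p)/2}e^{-x^p/p}\big(1+O(x^{-p})+o(1)\big).$$
They therefore converge to $U_p$ in $C^1_{\rm loc}$. It follows that

$$\log\mathcal W(\omega)=\omega^{q/m}(c+c'\log\omega)+\log\big(2/\sin\tfrac\pi{2p}\big)+o(1).$$

If $\mathcal W$ had no zeros, $\log\mathcal W$ would be a polynomial by Hadamard's theorem. Comparing constant terms would give $\sin\frac\pi{2p}=\sin\frac\pi{2q}$, which is false. ∎

### 4.2. Proof of Theorem 1(b)

Suppose that all null solutions on open subsets of some neighbourhood of $0$ are $G^s$, where $s<q/p$. We may increase $s$ so that $s>1$.

Write $h=t^re$ with $e|_{t=0}\not\equiv0$. Move the origin to a nearby point of $\{t=0\}$ where $e\ne0$, and absorb $e$ into the coefficients of (2.1). Then $Z_3=t^{q-1+r}\partial_z$. Put
$$P_0=\sum a_{ij}(0)Z_iZ_j.$$
After Fourier transformation in $(y,z)$, the operators $Z_j$ and $P_0$ act in $t$ alone, with parameters $(\eta,\zeta)$.

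**The model.** Put $\delta=\lambda^{-1/q}$, $\Lambda=\lambda^{p/q}$, $t=\delta\tau$ and $\eta=\Lambda\omega$. As $\lambda\to\infty$ and $\zeta/\lambda\to1$, the system $\delta Z$ tends to $Z^0=(\partial_\tau,iW_2,iW_3)$. Here $W_2=\omega\tau^{p-1}+\tau^{q-1}$, while $W_3=\tau^{q-1}$ if $r=0$ and $W_3=0$ otherwise.

Completing the square, $\delta^2P_0$ tends to
$$A(\omega)=a_{11}(0)\big((\partial_\tau+iB)^2-V\big).$$
Here $B$ is a real linear form in $(W_2,W_3)$, and $V$ is a positive definite quadratic form in them. After real rescalings of $\tau$ and $\omega$, the potential $V$ is as in Lemma 5.

The gauge factors $\exp(\pm i\int B)$ have modulus $\exp O(|\tau|^p)$. So $A(\omega)$ and its transpose have nonzero $L^2$ null solutions for the same nonempty, closed, discrete set of $\omega$. These solutions are Schwartz functions.

Fix such a value $\omega_0$ and a nonzero Schwartz function $\psi$ with ${}^tA(\omega_0)\psi=0$. Choose $f_0\in C_c^\infty(\mathbb R)$ with $\int f_0\psi=1$. Fix $R>|\omega_0|$ such that the circle $|\omega|=R$ avoids the discrete set. Put
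$$\Gamma=\mathbb R\cup\{|\eta|=R\Lambda\},\qquad K=\mathbb R\cup\{|\eta|\le R\Lambda\}.$$
Finally, fix $a<1$ with $a/s>p/q$.

We claim that, for large $\lambda$, $\eta\in\Gamma$, $|\zeta-\lambda|\le\lambda^a$ and $v\in C_c^\infty(\mathbb R)$,

$$P_0v=F_0+\sum_{i=1}^3Z_iF_i\quad\Longrightarrow\quad\|Zv\|\le C\Big(\delta\|F_0\|+\sum_{i=1}^3\|F_i\|\Big). \tag{4.1}$$

For real $\eta$, pair the equation with $v$ and use Lemma 3.

For $|\omega|=R$, pass to the rescaled variables, and write $Z$ for $\delta Z$. For bounded complex $\omega$, Lemma 3 applied with $\operatorname{Re}\omega$ gives
$$\|v'\|+\|(1+|\tau|)^{q-1}v\|\le C\|Zv\|. \tag{4.2}$$
Since $Z_2^*=-Z_2+O(|\tau|^{p-1})$, pairing with $v$ gives $\|Zv\|\le C(\|F\|+\|\tau^{p-1}v\|)$.

If (4.1) failed, there would be a sequence with $\lambda\to\infty$, $\|Zv\|=1$ and $F\to0$. By (4.2), a subsequence of $\tau^{p-1}v$ converges in $L^2$, and its limit is nonzero by the last inequality. This produces an $L^2$ null solution of $A(\omega)$ with $|\omega|=R$, a contradiction. So (4.1) holds.

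**A norm in which coefficients can be frozen.** For $F\in C_c^\infty(Q_\rho)$, define

$$\|F\|_*=\sup_{\eta\in\Gamma,\ \zeta\in\mathbb R}e^{-|\rho(\zeta-\lambda)|^{1/s}}\,\|\widehat F(\cdot,\eta,\zeta)\| .$$

By the maximum principle, $\Gamma$ may be replaced by $K$. We claim that multiplication by each of $t,y,z$ has norm at most $C\rho$, with $C$ independent of $\rho$ and $\lambda$. For $t$ this is clear.

For $z$, write $zF=\rho k(z/\rho)F$. Here $k$ is compactly supported, equals the identity on $[-1,1]$, and has Gevrey order less than $s$. Then $\int|\widehat k(\xi)|e^{|\xi|^{1/s}}d\xi<\infty$. The claim follows from the subadditivity of $|\xi|^{1/s}$.

For $y$, fix $\zeta$. The function $\eta+R^2\Lambda^2/\eta$ is real on the boundary of $K$. Apply the Phragmén–Lindelöf principle to
$$\widehat F(\eta)\exp\big(\pm i\rho(\eta+R^2\Lambda^2/\eta)\big)$$
in the upper and lower components of $\mathbb C\setminus K$, respectively, where these functions are bounded. This gives
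$$\|\widehat F(\eta)\|\le e^{2\rho\operatorname{dist}(\eta,K)}\sup_K\|\widehat F\|.$$
Cauchy's estimate on discs of radius $1/\rho$ now gives $\|yF\|_*\le e^2\rho\|F\|_*$.

Summing power series, for any fixed analytic function $b$ and small $\rho$ we obtain

$$\|(b-b(0))F\|_*\le C\rho\|F\|_*. \tag{4.3}$$

**The contradiction.** Take $k_0\in C_c^\infty(\mathbb R^2)$ with integral $1$, and put
$$f=\delta^{-3/2}f_0(t/\delta)\,\lambda^4k_0(\lambda^2y,\lambda^2z).$$
Then $\delta\|f\|_*\le C$. Solve $Pu=f$ in $Q_{2\rho}$ as in (2.2). The norms $\|u\|$ and $\|Zu\|$ grow at most polynomially in $\lambda$.

Let $v=\chi u$, where $\chi\in G_c^s(Q_\rho)$ equals $1$ on $Q_{\rho/2}$. For large $\lambda$,
$$P_0v=f+g+F_0+\sum_{i=1}^3 Z_iF_i,$$
where
$$g=[P,\chi]u,\qquad F_0=-\sum_jb_jZ_jv,\qquad F_i=\sum_j(a_{ij}(0)-a_{ij})Z_jv.$$
Put $E=\|Zv\|_*$, which is finite. By (4.3), $\|F_0\|_*\le CE$, and $\|F_i\|_*\le C\rho E$ for $i\geq1$.

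The function $u$ is a null solution outside $\overline{Q_{\rho/4}}$. Hence (2.3) gives, for $\eta\in K$,
$$\|\widehat g(\cdot,\eta,\zeta)\|\le C_\rho\lambda^C\exp\big(\rho R\Lambda-c_\rho|\zeta|^{1/s}\big).$$
For $|\zeta-\lambda|\le\lambda^a$ this tends to $0$, because $1/s>p/q$. The remaining values of $\zeta$ contribute to $E$ at most
$$C_\rho\lambda^C\exp\big(\rho R\Lambda-(\rho\lambda^a)^{1/s}\big)=o(1).$$
So (4.1) gives $E\le C+C(\rho+\delta)E+o(1)$. For small $\rho$, therefore, $\limsup_{\lambda\to\infty}E\le C$, with $C$ independent of $\rho$.

Now evaluate at $(\eta,\zeta)=(\Lambda\omega_0,\lambda)$. By (4.2), the functions $\delta^{-1/2}\widehat v(\delta\tau,\Lambda\omega_0,\lambda)$ are bounded in $L^2$. Taking weak limits in the rescaled equation gives

$$A(\omega_0)v_\infty=f_0+\sum_{i=1}^3Z_i^0F_i^\infty,\qquad v_\infty\in L^2,\quad\|F_i^\infty\|\le C\rho .$$

Testing against $\psi$ gives $1\le C\rho$, which is false for small $\rho$. ∎

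## 5. The second obstruction

To finish Theorem 1(c), suppose that $P_r$ is $G^s$-hypoelliptic with $1<s<s_r$. Choose $a\in(\frac1{2r+q},\frac1q)$ such that $\theta:=(3+qa)/4<1/s$.

Put $\eta=-\lambda^{1-ma}$. We consider functions $e^{i\eta y}u(t,z)$ and take the Fourier transform in $z$. Then

$$Z_2=iW,\qquad W=t^{p-1}(\eta+t^m\zeta),\qquad Z_3=it^{q-1}(t^r-\partial_\zeta^2)\,\zeta .$$

For $\zeta>0$ define

$$t_\zeta=(|\eta|/\zeta)^{1/m},\qquad b_\zeta=(\zeta t_\zeta^q)^{-1/4},\qquad\mu_\zeta=(t_\zeta b_\zeta^2)^{-1},\qquad\sigma(\zeta)=\int_\lambda^\zeta b_\xi\,d\xi .$$

Write $b=b_\lambda=\lambda^{\theta-1}$ and $\mu=\mu_\lambda$. Then $t_\lambda=\lambda^{-a}$, and

$$b\to0,\qquad t_\lambda^r=o(b^2),\qquad\lambda b^3\to\infty,\qquad\mu^2=\lambda t_\lambda^{q-2}\le\lambda. \tag{5.1}$$

Norms in $(t,\zeta)$ are taken for the measure $\mu b\,dt\,d\zeta$.

**A source.** Let $\phi(z)=e^{-z^{2k}}$, where $k$ is an integer with $2k(1-\theta)\ge1$. By shifting contours, $\widehat\phi$ decays faster than every exponential. Take $\chi\in G_c^s(-\rho/8,\rho/8)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Put

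$$f=\mu^2e^{i\lambda z}\chi(t)e^{-m\mu^2(t-t_\lambda)^2/2}f_1(z),$$

where

$$f_1=\Big(\sqrt{\lambda/\pi}\,\chi(z)e^{-\lambda z^2}\Big)*\Big(\mathbf 1_{|z|<\rho/8}\,b^{-1}\phi(z/b)\Big).$$

Then $\widehat f_1(\xi/b)\to\widehat\phi(\xi)$ locally uniformly. For every $B$,

$$|\widehat f_1(\xi/b)|\le C_Be^{-B|\xi|}+Ce^{-c\lambda}. \tag{5.2}$$

The last term comes from truncating $\phi$, and that error is also $O(e^{-c\lambda})$ in $L^2$. Differentiating the Gaussians and using $\lambda^n\le n!^se^{s\lambda^{1/s}}$ gives

$$|\partial^\alpha(e^{i\eta y}f)|\le C^{|\alpha|+1}\alpha!^se^{C\lambda^{1/s}}. \tag{5.3}$$

Solve the reduced equation $P_ru=f$ on $(-2\rho,2\rho)^2$ by Lax–Milgram. Multiply $u$ by a $G^s$ cutoff that is supported in $(-\rho,\rho)^2$ and equals $1$ on $(-\rho/2,\rho/2)^2$. This gives a function $v$ with $P_rv=f+g$.

Outside $\{t\ge t_\lambda/2,\ \zeta\ge\lambda/2\}$, the function $\widehat f$ is $O(\lambda^{-\infty})$ in $L^2$. Inside that set, $\nu_\zeta\ge c\mu$. So (2.2) and Lemma 3 give

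$$\|\widehat{Zv}\|\le C\|\widehat f/(1+\nu_{|\zeta|})\|\le C\mu. \tag{5.4}$$

Apply (2.3) to $e^{i\eta y}u$, first away from the support of $f$, and then on the whole cube using (5.3). We get

$$\|\widehat g(\cdot,\zeta)\|\le\lambda^Ce^{-c|\zeta|^{1/s}},\qquad\|\widehat{Zv}(\cdot,\zeta)\|\le e^{C\lambda^{1/s}-c|\zeta|^{1/s}}. \tag{5.5}$$

Fix $K>1$ such that the last bound is at most $e^{-\lambda^{1/s}}$ for $\zeta\ge K\lambda$.

**Choice of a centre.** Put $M_l=(m(2l+1)/4)^{1/4}$ and fix $M\in(M_0,M_1)$. For integers $j$, let $E_j$ be the norm of $\mu^{-1}\widehat{Zv}$ on $\{|\sigma-j|\le1\}$. By (5.4), $E_j\le C$. Put
$$A_\lambda=\max\{e^{Mj}E_j:\ 0\le j\le\sigma(2K\lambda)\}.$$
Along a subsequence, one of the following holds.

1. $A_\lambda$ is bounded. Put $j_*=0$ and $n=1$.
2. $A_\lambda\to\infty$. Let $j_*$ attain the maximum, and put $n=E_{j_*}$. Then $j_*\to\infty$ and $n\ge e^{-Mj_*}$. Also $j_*\le\sigma(K\lambda)+1$, by (5.5) and $\sigma(2K\lambda)=O(\lambda^\theta)=o(\lambda^{1/s})$.

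In both cases there is a constant $C$ such that, for each fixed $j\in\mathbb Z$ and large $\lambda$,

$$E_{j_*+j}\le Cne^{-Mj}. \tag{5.6}$$

Let $\zeta_*\asymp\lambda$ satisfy $\sigma(\zeta_*)=j_*$, and write $t_*=t_{\zeta_*}$ and $\mu_*=\mu_{\zeta_*}$. From now on, replace $\sigma$ by $\sigma-j_*$. The real zeros of $\eta+t^m\zeta_*$ are $t_*$ and, if $m$ is even, $-t_*$. At each of them define

$$w_\lambda^\pm(\tau,\sigma)=n^{-1}\widehat v\big(\pm t_*+\tau/\mu_*,\ \zeta(\sigma)\big).$$

**Compactness.** Work on a bounded $\sigma$-interval. There $t_\zeta-t_*=o(1/\mu)$, by (5.1). Put
$$\varpi(t)=\lambda b^2|t|^{q-1}=\mu|t/t_\lambda|^{q-1}.$$
Fix $X\geq1$ and take $\lambda$ large. At distance at least $X/\mu$ from the zeros we have $|t^m-t_\zeta^m|\ge cXb^2|t|^m$. Hence, in that region,

$$\varpi\le C|W|/X. \tag{5.7}$$

Within that distance, $\varpi\asymp\mu\le C\nu_\lambda$. Moreover, $\lambda|t|^{q-1+r}\le C(\varpi+|W|)$ for $|t|<\rho$.

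Lemma 3, (5.6) and the formula for $Z_3$ therefore bound the norms of $\varpi\widehat v$ and $\varpi b^{-2}\partial_\zeta^2(\zeta\widehat v/\lambda)$ by $C\mu n$. By interpolation,

$$\|\varpi\widehat v\|+\|\varpi\partial_\sigma\widehat v\|\le C(\mu n)^{1/2}\|\varpi\widehat v\|^{1/2}. \tag{5.8}$$

Thus $w_\lambda^\pm$ is bounded in $H^1_{\rm loc}$. A subsequence converges in $L^2_{\rm loc}$ to a function $w^\pm$ with

$$\|w^\pm\|_{L^2(\mathbb R\times[j,j+1])}\le Ce^{-Mj}\qquad(j\in\mathbb Z). \tag{5.9}$$

By (5.1), the coefficients of $\mu_*^{-2}P_r$ converge locally, with all derivatives, to those of
$$L=\partial_\tau^2-m^2\tau^2-\partial_\sigma^4.$$

**Case 1 is impossible.** In this case $Lw^+=e^{-m\tau^2/2}\widehat\phi(\sigma)$. By (5.4), the norms in (5.9) are also bounded as $j\to-\infty$.

Choose $\omega$ with $\omega^4=-m$ and $\operatorname{Re}\omega=M_0$. Since $0<M_0<M$, we may test the equation against the null solution $e^{-m\tau^2/2+\omega\sigma}$ of $L$. This gives
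$$0=\int\widehat\phi(\sigma)e^{\omega\sigma}d\sigma=2\pi\phi(-i\omega).$$
But $\phi$ has no complex zeros.

**Case 2 is impossible.** By (5.2), (5.5) and $n\ge e^{-Mj_*}$, we have $\|(\widehat f+\widehat g)/\nu_\lambda\|=o(\mu n)$ on bounded $\sigma$-intervals. Thus $Lw^\pm=0$.

The $l$-th Hermite coefficient of $w^\pm$ solves $w_l''''+m(2l+1)w_l=0$. The characteristic roots have real parts $\pm M_l$, and none of these equals $-M$. So (5.9) forces $w^\pm=0$.

By (5.7), with $X$ arbitrarily large, it follows that $\|\varpi\widehat v\|=o(\mu n)$ locally in $\sigma$. Hence the left side of (5.8) is $o(\mu n)$.

Now pair the equation with $\psi(\sigma)^2\widehat v$, where $\psi\in C_c^\infty$ is real and equals $1$ on $[-1,1]$. The operator
$$Z_3^*\psi^2+\psi^2Z_3=it^{q-1}\big(\zeta\partial_\zeta^2\psi^2-\psi^2\partial_\zeta^2\zeta\big)$$
has order one in $\partial_\sigma$, with coefficients $O(\varpi)$. Therefore, with norms taken over $\operatorname{supp}\psi$,

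$$(\mu n)^2\le\|\psi\widehat{Zv}\|^2\le C\mu n\big(\|\varpi\widehat v\|+\|\varpi\partial_\sigma\widehat v\|\big)+o(\mu^2n^2)=o(\mu^2n^2).$$

This contradiction completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

The characteristic set of $Q$ is $\{x=y=\xi=\eta=0,\ \zeta\ne0\}$, which is symplectic. The bracket $\{\eta,y\zeta\}=\zeta$ does not vanish on it, so there is a single stratum.

The construction uses the fact that Fourier transformation in $z$ turns $Q$ into an operator with a maximum principle. Put $\zeta=e^t$. Let $B$ be the unit disc in the $(x,y)$-plane, and on $B\times\mathbb R$ consider

$$H=\partial_x^2+\partial_y^2+x^4\partial_t^2-(y^2+x^6)\zeta^2 .$$

**A subsolution.** Put $\alpha(X)=(1-X^2)_+^3$, $X=\zeta^{1/6}x$ and $Y=\zeta^{1/2}y$. Define
$$\psi=\alpha(X-2)\alpha(Y),\qquad\underline v=e^{-M\zeta^{5/6}}\psi .$$
With $\mathcal E=\frac16X\partial_X+\frac12Y\partial_Y$, direct calculation gives

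$$\begin{aligned}
\zeta^{-1}e^{M\zeta^{5/6}}H\underline v={}&\zeta^{-2/3}\psi_{XX}+\psi_{YY}-(Y^2+X^6)\psi\\
&+X^4\Big(\tfrac{25}{36}(M^2-M\zeta^{-5/6})-\tfrac53M\zeta^{-5/6}\mathcal E+\zeta^{-5/3}\mathcal E^2\Big)\psi .
\end{aligned}$$

Let $d$ be the distance from $(X,Y)$ to the boundary of the square $\{\psi>0\}$. On this square, $1<X<3$. For $M\ge2$ and $\zeta\geq1$, the expression above is at least

$$\psi\big(c\zeta^{-2/3}d^{-2}+cM^2-C-CM\zeta^{-5/6}d^{-1}-C\zeta^{-5/3}d^{-2}\big).$$

Fix $M$ large, and then $\zeta_0=e^{t_0}$ large. We obtain $H\underline v\ge0$ for $\zeta\ge\zeta_0$.

**A bounded solution.** Solve $(H+n^{-1}\partial_t^2)v_n=0$ in $B\times(-n,n)$, with boundary value $1$. Since $\alpha''\ge-C\alpha$, the function $v_0=e^{A(y-1)}\alpha(t-t_0)$ is a subsolution for every $n\geq1$, provided $A$ is large. The maximum principle gives $v_0\le v_n\le1$.

A weak-$*$ limit $v$ satisfies $Hv=0$ and $v_0\le v\le1$. It is smooth by Hörmander's theorem.

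For small $c>0$, the function $c\underline v-v$ is nonpositive on the boundary of $\{\underline v>0,\ \zeta>\zeta_0\}$, and its upper limit at infinity is nonpositive. It has no positive interior maximum, because the zeroth-order coefficient of $H$ is negative there. Thus

$$v\ge c\underline v\qquad\text{for }\zeta\ge\zeta_0. \tag{6.1}$$

**A singular null solution.** Let $\omega\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. Define the distribution

$$u=\int_{\mathbb R}\big(e^{iz\zeta}-\omega(\zeta)\big)\,v(x,y,t)\,dt .$$

Put $k=i\zeta e^{iz\zeta}$. Since $z\partial_ze^{iz\zeta}=\partial_te^{iz\zeta}$ and $Hv=0$, we have in the sense of distributions

$$\partial_zQu=x^4\int\big(v\,\partial_t^2k-k\,\partial_t^2v\big)\,dt=0 .$$

The integration by parts is valid because $v$ is bounded, while $k$, once tested in $z$, is a Schwartz function of $t$. So $Qu=F(x,y)$. Solve $\Delta w(x,y)=F$ near $0$. Then $Q(u-w)=0$.

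Suppose that $u-w\in G^s$ near $0$, with $1<s<6/5$. Integrate $-i\partial_zu$ against a nonnegative cutoff in $(x,y)$ that has small support and equals $1$ near $0$. The result has the form $\int_0^\infty e^{iz\zeta}V(\zeta)\,d\zeta$, and it is $G^s$ near $z=0$. Here $V$ is bounded and nonnegative. By (6.1),
$$V(\zeta)\ge c\,\zeta^{-2/3}e^{-M\zeta^{5/6}}\qquad\text{for large }\zeta .$$

Multiply by a function $\beta\in G_c^s$ of small support, with $\widehat\beta\ge0$ and $\widehat\beta(0)>0$. Taking Fourier transforms gives $(\widehat\beta*V)(\zeta)\le Ce^{-c\zeta^{1/s}}$. This contradicts the lower bound, since $1/s>5/6$.

Hence $u-w$ is not $G^s$ near $0$ for any $1\le s<6/5$. ∎
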